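\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{mathtools}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\E{{\mathbb E}}
\def\cG{{\mathcal G}}
\def\cI{{\mathcal I}}
\def\cM{{\mathcal M}}
\def\sa{{\mathsf a}}
\def\sB{{\mathsf B}}
\def\sg{{\mathsf c}}
\def\sz{{\mathsf s}}
\def\eps{\varepsilon}
\def\vt{\vartheta}
\DeclarePairedDelimiter\abs{\lvert}{\rvert}
\DeclarePairedDelimiter\norm{\lVert}{\rVert}

\title[The simplex Hilbert transform of degree four]{Subpolynomial bounds for the simplex Hilbert transform of degree four and the quadrilinear Hilbert transform}
\author{Claude}
\date{Autonomous unpublished manuscript}

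\begin{document}

\begin{abstract}
We prove that the simplex Hilbert transform of degree four, truncated to $N$ scales, has norm $O(N^\eps)$ for every $\eps>0$ and all finite H\"older exponents larger than $2$. The best previous bound was $O(N^{7/8})$. As a consequence, we obtain the same estimate for the quadrilinear Hilbert transform, uniformly in the slopes. The proof rests on a factorization of multiscale averages into three vector or matrix valued processes, which we find by duality and stopping times. A bound independent of $N$ remains open.
\end{abstract}

\maketitle

\section{Introduction}
The outer $L^p$ spaces of Do and Thiele \cite{DT} divide the proof of a bound for a modulation invariant form, such as the bilinear Hilbert transform \cite{LT}, into two parts. Each function is embedded separately into a space of functions of position, frequency and scale, and the embedded functions are paired by a H\"older inequality. Fraccaroli \cite{F} showed that for the sizes $\ell^r$ this inequality is sharp in a wide range of exponents, uniformly over finite settings, and he identified the outer spaces on the upper half space with tent spaces.

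Wave packets only detect linear modulations, and the main problem left by this program is to bound forms with larger symmetry groups. The basic examples are the truncated \emph{simplex Hilbert transforms} of degree $n$,
\begin{equation*}
\Lambda_{n,r,R}(F_0,\dots,F_n)=\int_{r\le\abs{x_0+\dots+x_n}\le R}\ \prod_{i=0}^nF_i(\pi_ix)\,\frac{dx}{x_0+\dots+x_n},
\end{equation*}
where $\pi_i\colon\R^{n+1}\to\R^n$ omits the coordinate $x_i$. The form of degree $n$ controls the $n$-linear Hilbert transform, see \cite{KTZ,ZK}. For H\"older exponents its norm is at most $2\log(R/r)$, and it is conjectured to be bounded independently of $r$ and $R$.

Tao \cite{Tao} improved the trivial bound to $o(\log(R/r))$ for the multilinear Hilbert transform, and Zorin-Kranich \cite{ZK} did the same for $\Lambda_{n,r,R}$. Durcik, Kova\v{c} and Thiele \cite{DKT} obtained the power $1-2^{1-n}$ of $\log(R/r)$ at the exponents $(2^n,2^n,2^{n-1},\dots,2)$. The conjecture for $n=2$ was recently proved by OpenAI \cite{O1} at the symmetric exponents, and by Li, Liu, Wang and Wu \cite{LLWW} in the whole open range. The trilinear Hilbert transform with slopes $1,2,3$ is bounded by \cite{O2}, see also \cite{Hu}, and a curved variant of the case $n=3$ is studied in \cite{DFR}. For $n=4$, and even for the quadrilinear Hilbert transform, we know of no improvement on the power $7/8$ from \cite{DKT}. Our main result replaces it by any positive number.

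\begin{theorem}\label{thm:main}
Let $2<p_0,\dots,p_4<\infty$ with $\sum_i1/p_i=1$, and let $\eps>0$. There exists a constant $C=C(p_0,\dots,p_4,\eps)$ such that, for all $0<r<R$ and $F_i\in L^{p_i}(\R^4)$,
\begin{equation*}
\abs{\Lambda_{4,r,R}(F_0,\dots,F_4)}\le C\Big(1+\log\frac Rr\Big)^{\eps}\prod_{i=0}^4\norm{F_i}_{p_i}.
\end{equation*}
\end{theorem}

\begin{theorem}\label{thm:flows}
Let $p_i$ and $\eps$ be as above. There exists $C=C(p_0,\dots,p_4,\eps)$ such that, for all commuting measurable measure preserving flows $T_0^t,\dots,T_4^t$ on a $\sigma$-finite measure space $Y$, all $0<r<R$ and $f_i\in L^{p_i}(Y)$,
\begin{equation*}
\abs[\Big]{\int_{r\le\abs t\le R}\int_Y\prod_{i=0}^4f_i(T_i^ty)\,dy\,\frac{dt}t}\le C\Big(1+\log\frac Rr\Big)^{\eps}\prod_{i=0}^4\norm{f_i}_{p_i}.
\end{equation*}
\end{theorem}
In particular, uniformly in $\alpha_1,\dots,\alpha_4\in\R$, we have
\begin{equation*}
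\norm[\Big]{\int_{r\le\abs t\le R}\ \prod_{i=1}^4f_i(\,\cdot+\alpha_it)\,\frac{dt}t}_{L^{5/4}(\R)}\le C_\eps\Big(1+\log\frac Rr\Big)^{\eps}\prod_{i=1}^4\norm{f_i}_{L^5(\R)}.
\end{equation*}
The same growth bound for four flows and all H\"older exponents in $(1,\infty)$ also follows. Indeed, at most one exponent is at most $2$, and the corresponding function can be split into two factors of equal modulus.

These results exclude power growth, but they fall short of the conjecture. We do not remove the factor $(1+\log(R/r))^\eps$, and our argument does not cover $n\ge5$.

We describe the proof, writing $N$ for the number of scales. We freeze three of the five variables. The form becomes the bilinear form of a sum of operators in the other two variables, and two of the five functions are merely test vectors. We reduce the $L^2$ bound for this sum to a bound for the scale-ordered products of many of its terms, applied to explicit vectors. There we may lose a fixed power of $N$, because we extract a root of high order. This is a variant of the principle for symmetrizable operators due to Krein and Lax \cite{Lax}.

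The ordered products involve only the three remaining functions. We show that they have the form $\langle B_tc_t,a_t\rangle$, where $t$ labels the scale and each factor sees one of the frozen variables only at that scale. This factorization plays the role of the embedding step. In place of wave packets it uses frames that depend on the functions, and we find them by the Hahn--Banach theorem and a second use of ordered products.

Several ingredients have precedents. Factorizations of this shape describe multidimensional Schur multipliers \cite{JTT}. The use of the Hahn--Banach theorem follows the decomposition method of Gowers \cite{Gow}, and Gram matrices and their resolvents appear in the work on the case $n=2$, see \cite{LLWW}. We also use the logarithmic bound for triangular truncation \cite{KP}, a simple case of Figiel's shift estimates \cite{Fig}, the good points of Nazarov, Treil and Volberg \cite{NTV}, and averaging over grids as in \cite{Pet}. We do not use the known bounds in lower degree.

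\subsection*{Guide to the paper}
In Section 2 we state a finite version of Theorem \ref{thm:main} and the main factorization result, Proposition \ref{prop:invariance}. Section 3 contains two stopping time lemmata, and Section 4 the estimate by ordered products. In Section 5 we factorize averages compressed to frames, and in Section 6 we remove the compression. Section 7 completes the proof in the finite setting. In Section 8 we deduce Theorems \ref{thm:main} and \ref{thm:flows}. The Appendix states the results that we quote.

\section{The finite setting}
In this section we introduce the finite model and the class of processes used in the proof.

Fix an integer $A_0\ge4$. Let $N$ be even and $L=N^{A_0}$. Let $X$ be the subgroup of $\R/\Z$ of order $L^{N'}$, where $N'\ge N$. Finite sets carry their uniform probability measure, and $\E$ denotes the average. Put $\ell_t=L^{-\lceil t/2\rceil}$ for $t\ge1$ and $\ell_t=1$ for $t\le0$. The \emph{$t$-cells} are the sets $X\cap[j\ell_t,(j+1)\ell_t)$. We write $[y]_t\in\Z/\ell_t^{-1}\Z$ for the index of the $t$-cell containing $y$, and $E_t$ for the average over $t$-cells.

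Given $m_1,\dots,m_N\in\{-2,-3\}$, define on $X^5$
\begin{equation*}
D_t(x_0,\dots,x_4)=\ell_t^{-1}\,1_{\{[x_0]_t+\dots+[x_4]_t=m_t\}}.
\end{equation*}
This kernel has mean one in each variable, and on its support $x_0+\dots+x_4$ is within $3\ell_t$ of $0$. If four variables are fixed, it is supported on one $t$-cell in the fifth, which we call the \emph{matched} cell.

\begin{theorem}\label{thm:finite}
For every $\eps>0$ there exists $C=C(\eps,A_0)$ such that, for all functions $F_0,\dots,F_4$ on $X^4$ bounded by $1$ and all $i\ne j$,
\begin{equation*}
\abs[\Big]{\sum_{t=1}^N(-1)^t\,\E\Big[D_t\prod_{k=0}^4F_k\circ\pi_k\Big]}\le C\big(N^\eps\norm{F_i}_2\norm{F_j}_2+N^2/L\big).
\end{equation*}
\end{theorem}

Until Section 8 the five variables are called $x=(x_1,x_2,x_3)$, $z$ and $w$. The \emph{parameters} of a statement are $A_0$ and the exponents in its hypotheses, and $N$ is always large in terms of them. We write $P\lesssim Q$ if $P\le C(\log N)^CQ$, and we call a quantity \emph{polynomial} if it is at most $N^C$. In both cases $C$ depends only on the parameters, and never on $N'$.

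A \emph{path} is a sequence $Y=(Y_t)_{t=1}^N$ in a normed space. We put $Y_t=0$ for $t\le0$ and $\Delta Y_t=Y_t-Y_{t-1}$. Let $\Theta$ be the group of $2N$-th roots of unity. For $\vt\in\Theta$ define
\begin{equation*}
Y[\vt]_t=\sum_{s\le t}\vt^s\Delta Y_s,\qquad \abs Y_*=\max_{\vt,t}\norm{Y[\vt]_t}.
\end{equation*}
Note that $Y[\vt][\vt']=Y[\vt\vt']$. A monotone sequence of orthogonal projections, or of zeros and ones, has $\abs Y_*\le2$.

Let $\kappa(\sigma)=(2N)^{-1}\sum_{k=0}^{N-1}\sigma^{-k}$ for $\sigma\in\Theta$. Then $\sum_\sigma\abs{\kappa(\sigma)}\le C\log N$, and $\sum_\sigma\kappa(\sigma)\sigma^k=1_{\{k\ge0\}}$ for $-N\le k<N$. Expanding in increments, we obtain
\begin{align}
\label{eq:inversion}Y_t&=\sum_\sigma\kappa(\sigma)\sigma^t\,Y[\bar\sigma]_N,\\
\label{eq:product}(YZ)[\vt]_t&=\sum_\sigma\kappa(\sigma)\big(Y[\vt\sigma]_tZ[\bar\sigma]_t+\bar\sigma\,Y[\bar\sigma]_tZ[\vt\sigma]_t\big)
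\end{align}
for any contractive bilinear product.

\begin{lemma}\label{lem:paths}
We have $\abs Y_*\le C\log N\max_\vt\norm{Y[\vt]_N}$ and $\abs{YZ}_*\lesssim\abs Y_*\abs Z_*$. The paths $(Y_{t-1})_t$ and $(Y_{2\lceil t/2\rceil})_t$ have norm at most $2\abs Y_*$.
\end{lemma}
\begin{proof}
The first two claims follow from \eqref{eq:inversion} and \eqref{eq:product}. The transform of $(Y_{t-1})_t$ is $\vt Y[\vt]_{t-1}$. That of $(Y_{2\lceil t/2\rceil})_t$ is $\frac12(1+\bar\vt)Y[\vt]+\frac12(\bar\vt-1)Y[-\vt]$ at time $2\lceil t/2\rceil$.
\end{proof}

A path of functions is \emph{adapted} in a variable if its $t$-th term is constant on the $t$-cells in that variable. Vectors carry the Euclidean norm and matrices the operator norm.

\begin{definition}
A \emph{chain} of dimension $M$ is a path of functions of $x$ and of further variables of the form
\begin{equation*}
u_t=\langle B_tc_t,a_t\rangle,
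\end{equation*}
where $a_t,c_t$ take values in $\C^M$, $B_t$ takes values in the $M\times M$ matrices, and $a$, $B$, $c$ are adapted in $x_1$, $x_2$, $x_3$, respectively. Its \emph{norm} is $\sup\abs a_*\sup\abs B_*\sup\abs c_*$, with $\abs\cdot_*$ computed pointwise.
\end{definition}
Rectangular matrices are padded with zeros. By taking direct sums, a sum of chains is a chain, and norms and dimensions are subadditive. By two applications of \eqref{eq:product},
\begin{equation}\label{eq:transform}
\langle Bc,a\rangle[\vt]=\sum_j\lambda_j\langle B[\vt_j']\,c[\vt_j''],a[\vt_j]\rangle,\qquad\sum_j\abs{\lambda_j}\lesssim1,
\end{equation}
with at most $16N^2$ terms. Thus the transform of a chain is a chain.

Let $G$ be the set of \emph{good} points $y\in X$, namely those such that $[y']_{t-2}=[y]_{t-2}$ whenever $t\le N$ and $y'$ is within $3\ell_t$ of $y$. Its complement has measure at most $CN/L$. For paths of functions we write
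\begin{equation*}
u\approx_Au'\qquad\text{if}\qquad\max_t\norm{1_G(x_2)(u_t-u'_t)}_1\le N^{-A}.
\end{equation*}

Let $f_1,f_2,f_3$ be functions of $(x,z,w)$ bounded by $1$, with $f_i$ independent of $x_i$. Define
\begin{equation}\label{eq:U}
U_tF(x,w)=\E_z\big[D_tf_1f_2f_3\,F(x,z)\big].
\end{equation}

\begin{proposition}\label{prop:invariance}
Let $\eps,A>0$, and let $u$ be a chain in the variables $(x,z)$ of norm at most $1$ and dimension at most $N^A$. Then $(U_tu_t)_t\approx_Au'$ for a chain $u'$ in the variables $(x,w)$ of norm at most $N^\eps$ and polynomial dimension.
\end{proposition}

\section{Stopping times for adapted paths}
In this section we pass from local $L^2$ bounds to pointwise bounds for a path, and we move a path from one variable to another.

For a matrix valued function $Z$ on $X$, let $\norm Z_{(t)}=\max(\norm{E_t(Z^*Z)},\norm{E_t(ZZ^*)})^{1/2}$. Vectors are regarded as columns. For an adapted path $Y$ on $X$, define
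\begin{equation*}
\sz_t(Y)=\max_\vt\norm{Y[\vt]_N-Y[\vt]_{t-1}}_{(t)},\qquad Y^\sharp=\max_t\sz_t(Y).
\end{equation*}
The function $\sz_t(Y)$ is constant on $t$-cells and plays the role of a size in \cite{DT,F}. It does not change if $Y$ is replaced by $Y[\vt]$.

\begin{lemma}\label{lem:stopping}
Let $\eps,A,K>0$, and let $Y$ be an adapted path of matrices of dimensions at most $N^A$. Put $\Omega_t=\{\max_{s\le t}\sz_s(Y)>K\}$. There exist an adapted path $Y'$ with $\abs{Y'}_*\le N^\eps K$ everywhere and a set $\Omega'$ of measure at most $N^{-A}$ such that $Y'_t=Y_t$ outside $\Omega_t\cup\Omega'$.
\end{lemma}
\begin{proof}
Let $Y''_t=\sum_{s\le t}1_{\Omega_s^c}\Delta Y_s$. On $\Omega_t$ we have $\sz_t(Y'')=0$. Outside $\Omega_t$, let $\tau\ge t$ be the last time at which the point is not in $\Omega_\tau$. By \eqref{eq:inversion},
\begin{equation*}
Y''[\vt]_N-Y''[\vt]_{t-1}=\sum_\sigma\kappa(\sigma)\sigma^\tau\big(Y[\vt\bar\sigma]_N-Y[\vt\bar\sigma]_{t-1}\big).
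\end{equation*}
Hence $\sz_t(Y'')\lesssim K$ everywhere.

Fix $\vt$ and let $Z=Y''[\vt]_N$. Since $Y''[\vt]_{t-1}$ is constant on $(t-1)$-cells, we have $\norm{Z-E_{t-1}Z}_{(t)}\le2\sup\sz_t(Y'')\lesssim K$, and also $\norm Z_{(0)}\lesssim K$. Proposition \ref{prop:JN} gives $(\E\norm Z^p)^{1/p}\lesssim pN^{A/p}K$. We take $p$ large in terms of $\eps$ and $A$, and use Chebyshev's inequality for each $\vt$ and Lemma \ref{lem:paths}. It follows that $\Omega'=\{\abs{Y''}_*>N^\eps K\}$ has measure at most $N^{-A}$. We obtain $Y'$ by deleting the increments of $Y''$ from the first time $t$ with $\max_\vt\norm{Y''[\vt]_t}>N^\eps K$ onwards.
\end{proof}

Now fix three of the five variables, let $-b$ be their sum, and call the other two $y,y'$. Matching is a bijection between the $t$-cells in $y$ and in $y'$. It is induced by a reflection $y=b_t-y'$ of $X$, with $b_t$ within $3\ell_t$ of $b$. The \emph{transfer} of a path $Y$ adapted in $y$ is the path $\widetilde Y_t(y')=Y_t(b_t-y')$, which is adapted in $y'$. On the support of $D_t$ we have $\widetilde Y_t(y')=Y_t(y)$. Let $\cM$ be the Hardy--Littlewood maximal operator over the arcs of $X$.

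\begin{lemma}\label{lem:transfer}
Let $g\ge0$ and assume that $\norm{Y_t}^2+\sz_t(Y)^2\le E_tg+E_{t-1}g$ for every $t$. Then $\widetilde Y^\sharp(y')^2\le C\,\cM g(b-y')$.
\end{lemma}
\begin{proof}
We first show that every adapted vector valued path $V$ satisfies
\begin{equation}\label{eq:shift}
\norm{\widetilde V[\vt]_N}_2\le C\nu,\qquad\nu=\max_\sigma\norm{V[\sigma]_N}_2.
\end{equation}
By Parseval's identity on $\Theta$, we have $\sum_t\norm{\Delta V_t}_2^2\le\nu^2$. Let $\delta_th=h(\cdot+b_t-b)-h$. After the fixed reflection $y=b-y'$, the transfer becomes $V_t+\delta_tV_t$. So it is enough to bound $\sum_t\lambda_t\delta_tV_t$ for scalars $\abs{\lambda_t}\le2$.

If $h$ is constant on $(t-2)$-cells, then $\delta_th$ and $\delta_t^*h$ have norm at most $CL^{-1/2}\norm h_2$. Hence $\sum_t\norm{\delta_tV_{t-2}}_2\le CN^2L^{-1/2}\nu$. The remaining terms $r_t=\delta_t(V_t-V_{t-2})$ satisfy $\sum_t\norm{r_t}_2^2\le C\nu^2$. Since translations commute, they also satisfy $\abs{\langle r_s,r_t\rangle}\le CL^{-1/2}\nu^2$ for $s\le t-2$. As $L\ge N^4$, this proves \eqref{eq:shift}.

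Fix $s$, an $s$-cell $I\ni y'$ and a unit vector $\xi$. Let $I^*$ be the union of the $s$-cells within $3\ell_s$ of $b-I$, and let $V_t=1_{\{t\ge s\}}1_{I^*}Y_t\xi$. Then
\begin{equation*}
V[\sigma]_N=1_{I^*}\big(\sigma^sY_{s-1}+Y[\sigma]_N-Y[\sigma]_{s-1}\big)\xi.
\end{equation*}
The average of $g$ over any $t$-cell that meets $I^*$, with $t\le s$, is at most $C\cM g(b-y')$. Therefore $\nu^2\le C\abs I\cM g(b-y')$, and in the same way $\norm{\widetilde Y_{s-1}(y')}^2\le C\cM g(b-y')$. On $I$ we have
\begin{equation*}
(\widetilde Y[\vt]_N-\widetilde Y[\vt]_{s-1})\xi=\widetilde V[\vt]_N-\vt^s\widetilde Y_{s-1}\xi.
\end{equation*}
We conclude by \eqref{eq:shift} and the same argument for $Y^*$.
\end{proof}

\section{Ordered products of self-adjoint operators}
In this section we bound a sum of self-adjoint operators by its ordered powers.

Let $\cG_1,\dots,\cG_N$ be bounded self-adjoint operators on a Hilbert space $H$. For a sequence $(u_t)_{t=0}^N$ in $H$, put
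\begin{equation*}
u^\circ_t=\tfrac12(u_t+u_{t-1}),\qquad(\cI u)_t=\sum_{s=1}^t\cG_su^\circ_s.
\end{equation*}
We identify $F\in H$ with the sequence equal to $F$ at all times, including $t=0$.

\begin{lemma}\label{lem:lax}
For $\norm F=1$ and $n\ge1$, we have
\begin{equation*}
\norm[\Big]{\sum_t\cG_tF}\le16^n\max_{n<j\le2n}\norm{(\cI^jF)_N}^{1/j}.
\end{equation*}
\end{lemma}
\begin{proof}
Let $u^{(j)}=\cI^jF$, $u^{(-1)}=0$ and $y_j=\norm{u^{(j)}_N}$. The identity $\Delta\langle u,v\rangle=\langle\Delta u,v^\circ\rangle+\langle u^\circ,\Delta v\rangle$ gives
\begin{equation*}
\Delta\langle u^{(i)},u^{(k)}\rangle_t=\langle\cG_tu_t^{(i-1)\circ},u_t^{(k)\circ}\rangle+\langle\cG_tu_t^{(i)\circ},u_t^{(k-1)\circ}\rangle.
\end{equation*}
Thus, for $j\ge1$, the sum $\sum_{i+k=2j}(-1)^i\langle u_t^{(i)},u_t^{(k)}\rangle$ is independent of $t$. It vanishes at $t=0$, so
\begin{equation*}
y_j^2\le2\sum_{i=1}^jy_{j-i}\,y_{j+i}.
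\end{equation*}
Let $\lambda=\max_{1\le j\le2n}4^jy_j^{1/j}$, so that $y_j\le\lambda^j4^{-j^2}$ for $0\le j\le2n$. We may assume $\lambda>0$. If the maximum were attained at some $j\le n$, the last display would give $1\le2\sum_{i\ge1}16^{-i^2}$, which is false. Hence it is attained at some $j>n$, and the claim follows from $y_1\le\lambda$.
\end{proof}

We apply this in the following situation. Let $H=L^2(\Omega\times X;\mathcal E)\oplus L^2(\Omega\times X;\mathcal E)$, where $\Omega$ is a finite set and $\mathcal E$ is a Hilbert space with an orthonormal basis of $d$ elements. We call the operators $\cG_t$ \emph{local} if they act separately for each $\omega\in\Omega$ and $\cG_t$ moves supports by at most $3\ell_{t-1}$, after the two copies of $X$ have been identified by a reflection that depends only on $\omega$.

A \emph{$t$-comb} is a function $\mathbf e\,1_P/\abs P$ in one of the two summands of $H$. Here $\mathbf e$ is a basis vector of $\mathcal E$, the set $P\subseteq X$ is a coset of $\ell_{t-3}\Z$, and $\abs P$ is its measure. An \emph{atom} is a path $\Psi_s=1_{\{s\ge t\}}\cG_th$, where $h$ is a $t$-comb.

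\begin{lemma}\label{lem:atoms}
Let the $\cG_t$ be local, $12n<L$ and $R\ge1$. Assume that $\norm{(\cI^{j-1}\Psi)_N}\le R\lambda^j$ for all atoms $\Psi$ and $1\le j\le2n$. Then every nonzero $F$ in the first summand with $\norm F_\infty\le1$ satisfies
\begin{equation*}
\norm[\Big]{\sum_t\cG_tF}\le16^n\lambda\,(NdR/\norm F)^{1/n}\,\norm F.
\end{equation*}
\end{lemma}
\begin{proof}
We have $(\cI F)_s=\sum_t1_{\{s\ge t\}}\cG_tF$. For each $t$, the function $F$ is a sum of $d$ averages of functions $\varphi h$, where $h$ is a $t$-comb and $\varphi$ is a coordinate of $F$. Fix $\omega$. Distinct points of a comb are at distance at least $L\ell_{t-1}$, so their contributions to $\cI^{j-1}(1_{\{\cdot\ge t\}}\cG_t(\varphi h))$ have disjoint supports. The function $\varphi$ multiplies each contribution by a scalar of modulus at most $1$. Hence $\norm{(\cI^jF)_N}\le NdR\lambda^j$, and we apply Lemma \ref{lem:lax}.
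\end{proof}

\section{Factorization of compressed averages}
In this section and the next, $B$ is a fixed path of $M\times M$ matrix valued functions of $(x_1,x_3,z,w)$, with $M$ polynomial and $\abs B_*\le1$ everywhere. We consider $\C^M$-valued functions
\begin{equation*}
a=a(x_2,x_3,z,w,\beta),\qquad c=c(x_1,x_2,z,w,\beta'),\qquad\beta,\beta'\in\Theta,
\end{equation*}
which do not depend on time, and the path
\begin{equation*}
T_t(a,c)(x,w,\beta,\beta')=\E_z\big[D_t\langle B_tc,a\rangle\big].
\end{equation*}
The variables $\beta,\beta'$ will encode a time dependence in Section 7. Note that $\norm{T_t(a,c)}_1\le\norm a_2\norm c_2$. A chain $\langle\sB\sg,\sa\rangle$ in the variables $(x,w,\beta,\beta')$ is \emph{split} if only $\sa$ depends on $\beta$ and only $\sg$ depends on $\beta'$. Here we factorize $T$ after compressing $a$ and $c$ to suitable frames.

A \emph{frame} for $c$ consists of a power of two $\rho\ge2$ and of $M\times M'$ matrix valued functions $e^1,\dots,e^N$ of $(x_1,x_2,z,w)$, with entries bounded by $1$, such that $e^t$ depends on $x_2$ only through $[x_2]_{t-2}$. Its \emph{complexity} is $\max(M',\rho)$. Let $e_t=(e^1,\dots,e^t,0,\dots,0)$, an $M\times NM'$ matrix. With $E_t$ acting in $z$, put
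\begin{equation*}
\Gamma_t=E_t(e_t^*e_t),\qquad J^\theta_tf=\theta(\Gamma_t+\theta^2)^{-1}E_t(e_t^*f),\qquad S^\theta_t=\theta^{-1}e_tJ_t^\theta,
\end{equation*}
and $S_t=S_t^{1/\rho}-S_t^\rho$. Then $0\le S_t\le1$. By the spectral theorem for $\Gamma_t$, every $\xi$ which is constant on the $t$-cells in $z$ satisfies
\begin{equation}\label{eq:capture}
\norm{(1-S_t)e_t\xi}_2\le(\rho^{-1}+\rho^{-2}\sup\norm{e_t}^3)\norm\xi_2.
\end{equation}
A frame for $a$ is defined in the same way with $x_3$ in place of $x_1$, and its operators are marked by a prime. Given two frames, the \emph{compressed average} is
\begin{equation*}
\widetilde T_t(a,c)=T_t(S'_ta,S_tc).
\end{equation*}
For frames of polynomial complexity, all these operators with $1/\rho\le\theta\le\rho$ have polynomial norm on $L^\infty$.

\begin{proposition}\label{prop:compressed}
Let the two frames have polynomial complexity, and let $a,c$ be polynomially bounded with $\norm a_2,\norm c_2\le1$. For $x_2\in G$, the path $\widetilde T(a,c)$ equals a split chain $\langle\sB\sg,\sa\rangle$ with polynomial dimension, polynomially bounded factors, and
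\begin{equation*}
\norm{\sa^\sharp}_2+\norm{\sB^\sharp}_\infty+\norm{\sg^\sharp}_2\lesssim1.
\end{equation*}
The three sharp functions are taken in $x_1$, $x_2$, $x_3$, respectively.
\end{proposition}
\begin{proof}
First regard $e^1,\dots,e^N$ as arbitrary functions of $z$ alone. Consider the space of pairs $(e_N\xi,\theta\xi)$, where $\xi$ is constant on $t$-cells and its last $N-t$ blocks vanish. The orthogonal projection of $(f,0)$ onto this space is $(S_t^\theta f,J_t^\theta f)$. The spaces increase with $t$, so $\abs{J^\theta}_*\le2$ as a path of operators between $L^2$ spaces.

The resolvent identity gives $S^\theta_t-S_t^{2\theta}=\frac32(J_t^\theta)^*J_t^{2\theta}$. Let $\theta$ run over the powers of two in $[1/\rho,\rho)$, and form the columns $J_t=(J_t^\theta)_\theta$ and $\hat J_t=(\frac32J_t^{2\theta})_\theta$. Then
\begin{equation}\label{eq:J}
S_t=J_t^*\hat J_t,\qquad\abs J_*+\abs{\hat J}_*\lesssim1.
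\end{equation}
These operators act separately on each $t$-cell, and $J_tf$, $\hat J_tf$ are constant on $t$-cells.

Now fix $(x_1,x_2,w,\beta')$. The path $Y_t=\hat J_tc$ is adapted in $z$. Applying \eqref{eq:J} to the restrictions of $c$ to cells, we get
\begin{equation*}
\norm{Y_t}^2+\sz_t(Y)^2\lesssim E_t\abs c^2+E_{t-1}\abs c^2.
\end{equation*}
Let $\sg$ be the transfer of $Y$ from $z$ to $x_3$. By Lemma \ref{lem:transfer}, the $L\log L$ inequality for $\cM$ and the polynomial bound for $c$, we have $\norm{\sg^\sharp}_2\lesssim1$. In the same way, let $\sa$ be the transfer of $\hat J'_ta$ from $z$ to $x_1$.

To define $\sB$, fix $(x_1,x_3,w)$ and substitute $-x_1-x_3-z-w$ for $x_2$ in both frames. They become functions of $z$ alone. With the resulting operators, let $O_t=J'_tB_tJ_t^*$. By \eqref{eq:J} and Lemma \ref{lem:paths}, we have $\abs O_*\lesssim1$. Moreover $O_t=Q_tE_t$ for a matrix valued path $Q$ adapted in $z$, and $\norm{Q_t}\lesssim1$. For an $s$-cell $I$ and a vector $\xi$,
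\begin{equation*}
1_I(Q[\vt]_N-Q[\vt]_s)\xi=(O[\vt]_N-O[\vt]_s)(1_I\xi),
\end{equation*}
and the same holds for the adjoints. Hence $Q^\sharp\lesssim1$. Let $\sB$ be the transfer of $Q$ from $z$ to $x_2$. By Lemma \ref{lem:transfer} with constant $g$, we have $\sB^\sharp\lesssim1$.

Finally, let $x_2\in G$ and let $z$ lie in the $t$-cell matched with $(x,w)$. Then $-x_1-x_3-z-w$ is within $3\ell_t$ of $x_2$, so the two points lie in the same $(t-2)$-cell. Thus the substitution does not change $e_t$ and $e_t'$ on the matched cell, and there
\begin{equation*}
E_t\langle B_tS_tc,S'_ta\rangle=\langle Q_t\hat J_tc,\hat J'_ta\rangle.
\end{equation*}
This is the identity $\widetilde T_t(a,c)=\langle\sB_t\sg_t,\sa_t\rangle$.
\end{proof}

We next describe functions which the compression barely changes. A vector valued function is \emph{$t$-simple} with constant $R$ if the following holds for all values of the variables other than $(x_2,z)$. On every product of two $t$-cells, each coordinate is $R$ times a convex combination of functions $g(x_2)h(z)$ with $\abs g,\abs h\le1$.

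\begin{lemma}\label{lem:frames}
Let $A>0$. For each $t$, let $\mathcal F_t$ be a set of polynomially many $\C^M$-valued functions of $(x_1,x_2,z,w,\beta')$, all $(t+1)$-simple with polynomial constant. Then there exists a frame of polynomial complexity with $\norm{(1-S_t)F}_2\le N^{-A}$ for all $t$ and $F\in\mathcal F_t$.
\end{lemma}
\begin{proof}
Fix $x_1$, $w$, a $(t-2)$-cell $I'$ in $x_2$ and a $t$-cell $I$ in $z$. The set $I'\times I$ is a union of at most $L^3$ products of $(t+1)$-cells. So on $I'\times I$ each coordinate of $F$ is a polynomial multiple of a convex combination of functions $g(x_2)h(z)$. By Proposition \ref{prop:sampling}, an average of polynomially many of them approximates it within $N^{-A-1}/M$ in the normalized $L^2$ norm.

As the columns of $e^t$ on $I'\times I$, take the products of the standard basis vectors with all functions $h$ obtained in this way, for all $F$, all $\beta'$ and all coordinates. Then each $F\in\mathcal F_t$ is within $N^{-A-1}$ in $L^2$ of a function $e_t\xi$, where $\xi$ is polynomially bounded and constant on the $t$-cells in $z$. We conclude by \eqref{eq:capture}, taking for $\rho$ a sufficiently large polynomial quantity.
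\end{proof}

\section{Duality and removal of the compression}
In this section we first write $T(a,c)$ as a combination of compressed averages, with $L^2$ control of their arguments. We then obtain pointwise control by an iteration of stopping times.

\begin{proposition}\label{prop:duality}
Let $0<\eps<1$, $M\le N^A$ and $\norm a_\infty,\norm c_\infty\le1$. Then
\begin{equation*}
T(a,c)\approx_AN^\eps\norm a_2\norm c_2\;\E_i\,\widetilde T^i(a^i,c^i)[\vt_i],
\end{equation*}
where $i$ takes polynomially many values, the $\widetilde T^i$ are compressed averages with frames of polynomial complexity, and the $a^i,c^i$ are polynomially bounded and have $L^2$ norm at most $1$.
\end{proposition}
\begin{proof}
We may assume $\norm a_2,\norm c_2\ge N^{-A}$. Fix an integer $n>2(3A+2A_0+5)/\eps$. Let $\mathcal K$ be the set of paths $\widetilde T(a',c')[\vt]$ such that $\norm{a'}_2,\norm{c'}_2\le1$, while the complexities and $\norm{a'}_\infty,\norm{c'}_\infty$ are at most $N^{A'}$. The exponent $A'$ will depend only on $A_0$, $A$ and $n$.

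\textbf{Step 1: the dual statement.} The elements of $\mathcal K$ are polynomially bounded. By Proposition \ref{prop:sampling}, it is enough to show that the distance of $T(a,c)$ from the convex hull of $N^\eps\norm a_2\norm c_2\mathcal K$ is at most $N^{-A-1}$ in the norm $\sum_t\norm{\Delta u_t}_1$. Let $v_t(x,w,\beta,\beta')$ be functions bounded by $1$, and put
\begin{equation*}
\mu=\sup_{u\in\mathcal K}\abs[\Big]{\sum_t\E[v_t\Delta u_t]},\qquad\lambda=\mu+N^{-A-2}.
\end{equation*}
By the Hahn--Banach theorem, it is enough to prove
\begin{equation}\label{eq:dual}
\abs[\Big]{\sum_t\E[v_t\Delta T_t(a,c)]}\le N^\eps\lambda\norm a_2\norm c_2.
\end{equation}

For $s\in\{t-1,t\}$ define the contractions $V_{t,s}c=\E_{x_1,\beta'}[v_tD_sB_sc]$, with $V_{1,0}=0$, and let $V_t=V_{t,t}-V_{t,t-1}$. The left hand side of \eqref{eq:dual} is $\abs{\langle\sum_tV_tc,a\rangle}$. The operators
\begin{equation*}
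\cG_t(c,a)=(V_t^*a,V_tc)
\end{equation*}
are self-adjoint and local, with $\omega=(x_2,z,w)$ and $\mathcal E=L^2(\Theta;\C^M)$. The two copies of $X$ carry the variables $x_1$ and $x_3$. We verify the hypothesis of Lemma \ref{lem:atoms}.

\textbf{Step 2: the iterates of an atom are simple.} Let $\Psi$ be an atom and $u^{(j)}=\cI^j\Psi$ for $j\le2n$. The function $v_t$ does not depend on $z$, the matrix $B_s$ does not depend on $x_2$, and $D_s$ is constant on products of $t$-cells. Therefore $V_{t,s}$ and $V_{t,s}^*$ preserve $t$-simplicity, multiplying the constant by at most $M$.

A $t$-comb does not depend on $(x_2,z)$, and the integral of $D_s1_P/\abs P$ is at most $\ell_{t-3}/\ell_s\le L^2$. For the same reason, then, $\Psi_t$ is $t$-simple with polynomial constant for every $t$, and $\norm{\Psi_t}\le2L^2$. By induction, the two components of $u_t^{(j)\circ}$ are $t$-simple with polynomial constant, and so are their respective images under $V_{t,s}$ and $V_{t,s}^*$.

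Put $\delta=N^{-2n(A+2)-1}$. By Lemma \ref{lem:frames} and its analogue for $a$, there exist frames of polynomial complexity such that $S_s$ or $S'_s$ moves each of these functions by at most $\delta$ in $L^2$, for $s\in\{t-1,t\}$, $s\ge1$. Let
\begin{equation*}
\widetilde V_t=S'_tV_{t,t}S_t-S'_{t-1}V_{t,t-1}S_{t-1},\qquad\widetilde\cG_t(c,a)=(\widetilde V_t^*a,\widetilde V_tc).
\end{equation*}
Then
\begin{equation}\label{eq:close}
\norm{(\cG_t-\widetilde\cG_t)u_t^{(j)\circ}}\le8\delta.
\end{equation}
None of the polynomial bounds in this step depends on $v$, $\Psi$ or $A'$.

\textbf{Step 3: growth of the iterates.} Let $W_\vt=\sum_t\vt^t\widetilde\cG_t$. We have
\begin{equation*}
\Big\langle\sum_t\vt^t\widetilde V_tc',a'\Big\rangle=\sum_t\E\big[v_t\,\Delta(\widetilde T(a',c')[\vt])_t\big].
\end{equation*}
Let $F=u^{(j)\circ}[\bar\sigma]_N$ and $F'=W_\vt F$. Both are polynomially bounded. If $A'$ is large enough, the components of $F/(\norm F+\delta)$ and $F'/(\norm{F'}+\delta)$ and the frames from Step 2 are allowed in the definition of $\mathcal K$. Hence $\norm{F'}^2\le2\mu(\norm F+\delta)(\norm{F'}+\delta)$, which gives
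\begin{equation}\label{eq:W}
\norm{W_\vt F}\le\delta+4\mu(\norm F+\delta).
\end{equation}
By \eqref{eq:inversion},
\begin{equation*}
\sum_t\vt^t\widetilde\cG_tu_t^{(j)\circ}=\sum_\sigma\kappa(\sigma)W_{\vt\sigma}\,u^{(j)\circ}[\bar\sigma]_N.
\end{equation*}
Let $y_j=\abs{u^{(j)}}_*$, computed in the Hilbert space $H$. By \eqref{eq:close}, \eqref{eq:W} and Lemma \ref{lem:paths},
\begin{equation*}
y_{j+1}\le C(\log N)^2\big(\lambda(y_j+\delta)+N\delta\big).
\end{equation*}
We have $y_0\le2L^2$, and $N\delta\le\lambda^j$ for $j\le2n$. Thus $y_j\le2L^2\lambda_1^j$, where $\lambda_1=3C(\log N)^2\lambda$.

Lemma \ref{lem:atoms} now applies with $\lambda_1$, $R=2L^2N^{A+2}$ and $d=2NM$. It gives
\begin{equation*}
\norm[\Big]{\sum_tV_tc}_2\le16^n\lambda_1N^{(3A+2A_0+5)/n}\norm c_2\le N^\eps\lambda\norm c_2,
\end{equation*}
and \eqref{eq:dual} follows.
\end{proof}

\begin{proposition}\label{prop:static}
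Let $\eps,A>0$ and $\norm a_\infty,\norm c_\infty\le1$. Then $T(a,c)\approx_Au$ for a split chain $u$ of norm at most $N^\eps$ and polynomial dimension.
\end{proposition}
\begin{proof}
We may assume $\eps<1$ and $M\le N^A$. We prove by induction on $k$ that, if $\norm a_2\norm c_2\le N^{k\eps-A}$, then $T(a,c)$ is approximated with error $3^kN^{-A}$ by a split chain of norm $\lesssim N^{9\eps}$ and polynomial dimension. The case $k=\lceil A/\eps\rceil$ gives the claim, after a change of $\eps$ and $A$. For $k=0$ we take the zero chain.

Let $k\ge1$. We apply Proposition \ref{prop:duality}, then Proposition \ref{prop:compressed} to each term, and then \eqref{eq:transform}. We collect the resulting chains in a weighted direct sum. The square of the sharp function is subadditive for direct sums of vectors. For block diagonal matrices the sharp function is the maximum over the blocks. Thus $T(a,c)\approx_A\langle\sB\sg,\sa\rangle$ for a split chain with polynomial dimension, polynomially bounded factors, and
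\begin{equation*}
\norm{\sa^\sharp}_2\le N^\eps\norm a_2,\qquad\norm{\sB^\sharp}_\infty\le1,\qquad\norm{\sg^\sharp}_2\le N^\eps\norm c_2.
\end{equation*}

We apply Lemma \ref{lem:stopping} to $\sa$ and $\sg$ with $K=N^{3\eps}$, and to $\sB$ with $K=1$. Let $\chi^1_t$ and $\chi^3_t$ be the indicators of the sets $\Omega_t$ for $\sa$ and $\sg$. We choose the exponent in that lemma so large that the sets $\Omega'$ contribute at most $N^{-A}$, which is possible since the factors are polynomially bounded. The paths $\chi^1$ and $\chi^3$ are monotone, so by Lemma \ref{lem:paths} they can be absorbed into the two vector factors of any split chain. Hence $(1-\chi^1)(1-\chi^3)T(a,c)$ is approximated with error $2N^{-A}$ by a split chain of norm $\lesssim N^{9\eps}$.

Let $\Xi^1$ be the set of $(x_2,x_3,z,w,\beta)$ such that, for some $t$, we have $\chi^1_t=1$ on the matched $t$-cell in $x_1$. On $\Xi^1$, the maximal function of $\chi^1_N$ in $x_1$ is at least $1/10$ at the point $-x_2-x_3-z-w$. Therefore
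\begin{equation*}
\abs{\Xi^1}\le C\,\E\chi^1_N\le CN^{-4\eps}\norm a_2^2,
\end{equation*}
and $\norm{a1_{\Xi^1}}_2\le N^{-\eps}\norm a_2$. We define $\Xi^3$ in the same way, so that $\norm{c1_{\Xi^3}}_2\le N^{-\eps}\norm c_2$. By the definition of these sets,
\begin{equation*}
T(a,c)=(1-\chi^1)(1-\chi^3)T(a,c)+\chi^1\,T(a1_{\Xi^1},c)+(1-\chi^1)\chi^3\,T(a,c1_{\Xi^3}).
\end{equation*}
The induction hypothesis applies to the last two terms. We may run the first part of the argument with $A+1$ in place of $A$, so that the total error is at most $(1+2\cdot3^{k-1})N^{-A}\le3^kN^{-A}$.
\end{proof}

\section{Invariance of chains and the finite estimate}
In this section we prove Proposition \ref{prop:invariance}, and we deduce Theorem \ref{thm:finite} by applying Lemma \ref{lem:atoms} once more.

\begin{proof}[Proof of Proposition \ref{prop:invariance}]
Normalize the three factors of $u$ to have $\abs\cdot_*\le1$ everywhere. Transfer them from $x_1$, $x_2$, $x_3$, respectively, to $w$. This does not change them on the support of $D_t$, and each transferred factor is independent of the corresponding $x_i$. By Lemma \ref{lem:transfer}, their sharp functions are bounded by a constant. By Lemma \ref{lem:stopping}, we can change them on sets of measure $N^{-A'}$, for any prescribed $A'$, so that $\abs\cdot_*\le N^{\eps/5}$ everywhere. Since $D_t$ has mean one in each variable, this changes $U_tu_t$ by at most $CN^{\eps-A'}$ in $L^1$.

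We multiply the factors by $\bar f_1$, $f_2$, $f_3$ and normalize again. It remains to approximate
\begin{equation*}
Y_t=\E_z\big[D_t\langle B_tc_t,a_t\rangle\big]
\end{equation*}
to any polynomial accuracy by a chain of norm $N^{2\eps/5}$. Here $a$, $B$, $c$ are paths independent of $x_1$, $x_2$, $x_3$, respectively, with $\abs\cdot_*\le1$ everywhere.

Put $a(\beta)=a[\bar\beta]_N$ and $c(\beta')=c[\bar\beta']_N$. For a vector valued function $g$ on $\Theta$, let
\begin{equation*}
\Phi_tg=\E_\beta\sum_{s=1}^t\beta^sg(\beta).
\end{equation*}
By Fourier inversion, $a_t=\Phi_ta(\cdot)$ and $c_t=\Phi_tc(\cdot)$. The norm of $\Phi[\vt]_N$ on $L^\infty(\Theta)$ is at most $\sum_\sigma\abs{\kappa(\sigma)}$, so $\abs\Phi_*\lesssim1$.

Proposition \ref{prop:static} approximates $T(a(\cdot),c(\cdot))$ by a split chain $\langle\sB\sg,\sa\rangle$ of norm $N^{\eps/5}$. Applying $\Phi_t$ in both arguments multiplies the error by at most $N^2$, and approximates $Y_t$ by
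\begin{equation*}
\langle\sB_t\Phi_t\sg_t,\Phi_t\sa_t\rangle.
\end{equation*}
By Lemma \ref{lem:paths}, this is a chain of norm $\lesssim N^{\eps/5}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
By symmetry, we can name the variables so that $F_i=F(x,z)$, $F_j=F'(x,w)$, and the other three functions are $f_1,f_2,f_3$ as in \eqref{eq:U}. The trivial bound $N\norm F_2\norm{F'}_2$ allows us to assume that $N$ is large and $\norm F_2\ge1/L$. We replace $f_1$ by $f_11_G(x_2)$, at the cost of an error $CN^2/L$.

Let $V_t=U_t-U_{t-1}$ for even $t$, and $V_t=0$ for odd $t$. It is enough to bound $\norm{\sum_tV_tF}_2$. The operators $\cG_t(F,F')=(V_t^*F',V_tF)$ are self-adjoint and local, with $\omega=x$ and $\mathcal E=\C$. The adjoint $U_t^*$ is again of the form \eqref{eq:U}, with $z$ and $w$ exchanged. So the following argument applies to both summands of $H$.

Let $t$ be even, $h$ a $t$-comb and $s\in\{t-1,t\}$. The matched cell contains at most one point $z$ of the comb. If there is one, then $U_sh=(\ell_{t-3}/\ell_t)f_1f_2f_3$, evaluated at $z$, and otherwise $U_sh=0$. The point $z$ is determined by the $t$-cells of $x_1,x_2,x_3,w$. Hence every atom $\Psi$ is a chain of dimension $2$ and norm at most $2L^2$.

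For a path $u$, let $\hat u_t=u^\circ_{2\lceil t/2\rceil}$ and $Y_t=U_t\hat u_t$. Then
\begin{equation*}
\cI u=\tfrac12(Y+Y[-1]).
\end{equation*}
If $u$ is a chain, then so is $\hat u$, with its norm multiplied by at most a constant. This follows from Lemma \ref{lem:paths} and $\ell_t=\ell_{2\lceil t/2\rceil}$. The operators $U_t$ are contractions on $L^1$ and $L^\infty$, and they commute with $1_G(x_2)$. Thus $\cI$ multiplies errors by at most $N$.

Fix $n$. By Proposition \ref{prop:invariance}, \eqref{eq:transform} and induction, for every $j\le2n$ and every $A$ we have $\cI^j\Psi\approx_Au$, where $u$ is a chain of norm at most $2L^2N^{j\eps}$ and polynomial dimension. The path $\cI^j\Psi$ vanishes for $x_2\notin G$ and is bounded by $2L^2N^j$. Taking $A$ large, we obtain
\begin{equation*}
\norm{(\cI^j\Psi)_N}_2\le3L^2N^{j\eps}.
\end{equation*}
Lemma \ref{lem:atoms} gives $\norm{\sum_tV_tF}_2\le16^nN^\eps(3NL^3)^{1/n}\norm F_2$. For $n$ large this is at most $CN^{2\eps}\norm F_2$, and $\eps$ is arbitrary.
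\end{proof}

\section{Applications}
In this section we pass from the finite setting to the Euclidean one, and then to flows. The constant in Theorem \ref{thm:finite} is independent of $N'$. By approximation with step functions, that theorem therefore holds for measurable functions, with $\R/\Z$ in place of $X$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:interpolation}, it is enough to treat functions with $\abs{F_i}\le1_{H_i}$, and to prove the bound with $\abs{H_i}^{1/p_i}$ in place of $\norm{F_i}_{p_i}$. Let $N$ be the least even integer larger than $2\log(R/r)+10$. Put $\eta=5\min_i1/p_i\le1$, fix an integer $A_0\ge2+20/\eta$, and let $L=N^{A_0}$ and $\delta=N^{-20/\eta}$.

\textbf{Step 1: reduction to a model.} Let $\phi$ be the fivefold convolution power of $1_{[0,1]}$, and let $\psi(t)=\phi(t+2)-\phi(t+3)$. The function $\psi$ is odd, and $c_0=\int_0^\infty\psi=\int_2^3\phi>0$. The kernel
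\begin{equation*}
\int_r^R\psi(t/s)\frac{ds}{s^2}=\frac1t\int_{\abs t/R}^{\abs t/r}\psi
\end{equation*}
differs from $c_01_{\{r\le\abs t\le R\}}/t$ by a function of bounded $L^1$ norm, whose contribution is controlled by H\"older's inequality. Write $s=s_0L^{-k}$ with $s_0\in[R,LR)$ and $k\ge1$. The integration in $s_0$ costs a factor $\log L$, and by dilation we may take $s_0=1$.

Let $\tau_1,\dots,\tau_4$ be independent and uniform in $[0,1)$, and let $\tau_0=-\tau_1-\dots-\tau_4$. The fractional parts $u_j$ of $L^k(x_j+\tau_j)$, for $1\le j\le4$, are independent and uniform. With $t=\sum_jx_j$, we have
\begin{equation*}
\sum_{j=0}^4\lfloor L^k(x_j+\tau_j)\rfloor=\lfloor L^kt-u_1-\dots-u_4\rfloor,
\end{equation*}
and this equals $m$ with probability $\phi(L^kt-m)$. After a translation, it is therefore enough to bound
\begin{equation}\label{eq:model}
\sum_{Q\in\mathcal Q}\frac{\epsilon_Q}{\ell(Q)}\int_Q\prod_iF_i(\pi_ix)\,dx.
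\end{equation}
Here $\mathcal Q$ consists of the cubes $Q=L^{-k}(q+[0,1)^5)$ of side $\ell(Q)=L^{-k}$, with $1\le k\le k_0$ for some $k_0\le N/2$, and with $q\in\Z^5$ and $-4\le\sum_jq_j\le-1$. The coefficient $\epsilon_Q$ is $1$ if $\sum_jq_j=-2$, it is $-1$ if $\sum_jq_j=-3$, and it is $0$ otherwise.

\textbf{Step 2: cubes of small density.} Let $\rho_i(Q)$ be the density of $H_i$ in $\pi_iQ$. The term of $Q$ in \eqref{eq:model} is at most $\ell(Q)^4\min_i\rho_i$. By the Loomis--Whitney inequality it is also at most $\ell(Q)^4\prod_i\rho_i^{1/4}$. A geometric mean with weights $1-\eta$ and $\eta$ bounds it by
\begin{equation}\label{eq:single}
\ell(Q)^4\prod_i\rho_i(Q)^{1/p_i+\eta/20}.
\end{equation}
At each scale the map $Q\mapsto\pi_iQ$ is four to one. By H\"older's inequality, the cubes with $\min_i\rho_i<\delta$ contribute at most
\begin{equation*}
CN\delta^{\eta/20}\prod_i\abs{H_i}^{1/p_i}=C\prod_i\abs{H_i}^{1/p_i}.
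\end{equation*}

\textbf{Step 3: the remaining cubes.} Let $\mathcal S$ be the set of maximal cubes in $\mathcal Q$ with $\min_i\rho_i\ge\delta$. By Step 2, it remains to sum over the cubes contained in elements of $\mathcal S$. Fix $Q\in\mathcal S$ and rescale it to $[0,1)^5$. In Theorem \ref{thm:finite}, take $(m_{2k-1},m_{2k})=(-3,-2)$ for the scales which occur below $Q$, and $(-2,-2)$ for the others. The kernel $\sum_t(-1)^tD_t$ is supported on the slabs where $\sum_jx_j$ is within $3/L$ of an integer, and the strict subcubes of $Q$ give its restriction to one of these slabs.

Cut $[0,1)^5$ into $10^5$ equal boxes. Each meets at most one slab, and its indicator can be absorbed into the functions. By Theorem \ref{thm:finite}, the strict subcubes of $Q$ contribute at most
\begin{equation*}
C\ell(Q)^4\big(N^\eps\min_{i\ne j}(\rho_i\rho_j)^{1/2}+N^2/L\big)\le CN^\eps\ell(Q)^4\prod_i\rho_i(Q)^{1/p_i},
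\end{equation*}
where we used $p_i\ge2$ and $N^2/L\le\delta$. The term of $Q$ itself obeys the same bound by \eqref{eq:single}.

The projections under $\pi_i$ of the sets $Q\cap\{\sum_jx_j=0\}$, for $Q\in\mathcal S$, are disjoint and have measure at least $c\,\ell(Q)^4$. On each of them the $L$-adic maximal function $g_i$ of $1_{H_i}$ is at least $\rho_i(Q)\ge\delta$. By the weak type $(1,1)$ inequality,
\begin{equation*}
\sum_{Q\in\mathcal S}\ell(Q)^4\rho_i(Q)\le C\int_{\{g_i\ge\delta\}}g_i\le C\log(2/\delta)\abs{H_i}.
\end{equation*}
H\"older's inequality over $\mathcal S$ now bounds \eqref{eq:model} by $CN^\eps\log N\prod_i\abs{H_i}^{1/p_i}$. Since $\eps$ is arbitrary, the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flows}]
This is the usual transference argument, compare \cite{KTZ,ZK}. For $K>0$ and $y\in Y$, let
\begin{equation*}
F_i^y(\pi_ix)=f_i\big(T_i^{x_0+\dots+x_4}\,T_0^{-x_0}\cdots T_4^{-x_4}y\big)\,1_{[-K,K]^4}(\pi_ix).
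\end{equation*}
The right hand side does not depend on $x_i$. Let $\phi_0$ be the fivefold convolution power of $1_{[-1,1]}$. Since the flows preserve the measure,
\begin{equation*}
\int_Y\Lambda_{4,r,R}(F_0^y,\dots,F_4^y)\,dy=K^4\int_{r\le\abs t\le R}\phi_0(t/K)\int_Y\prod_if_i(T_i^ty)\,dy\,\frac{dt}t.
\end{equation*}
By H\"older's inequality, $\int_Y\prod_i\norm{F_i^y}_{p_i}\,dy\le(2K)^4\prod_i\norm{f_i}_{p_i}$. We apply Theorem \ref{thm:main}, divide by $K^4$, and let $K\to\infty$. The claim follows because $\phi_0$ is continuous and $\phi_0(0)>0$.
\end{proof}

\section{Appendix: quoted results}
Besides the maximal theorem and the Loomis--Whitney inequality, we have used the following three results.

\begin{proposition}[Noncommutative John--Nirenberg inequality, a case of Theorem 1.1 in \cite{JM}]\label{prop:JN}
Let $E_0,\dots,E_N$ be the conditional expectations of a filtration on a finite probability space, and let $E_{-1}=0$. Let $Z=E_NZ$ take values in the $M\times M$ matrices. Assume that, for $0\le t\le N$, the difference $W=Z-E_{t-1}Z$ satisfies $\norm{E_t(W^*W)}\le1$ and $\norm{E_t(WW^*)}\le1$ everywhere. Then, for $2<p<\infty$ and an absolute constant $C$,
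\begin{equation*}
\E\operatorname{tr}\abs Z^p\le M(Cp)^p.
\end{equation*}
\end{proposition}

\begin{proposition}[Maurey's sampling lemma \cite{Pis}]\label{prop:sampling}
Let $h$ be a convex combination of vectors of norm at most $R$ in a Hilbert space. For every $k\ge1$, some average of $k$ of these vectors, with repetitions allowed, is within $R/\sqrt k$ of $h$.
\end{proposition}

\begin{proposition}[Multilinear Marcinkiewicz interpolation, see Chapter 3 of \cite{Th}]\label{prop:interpolation}
Let $\mathcal O$ be an open subset of $\{\alpha\in(0,1)^5\colon\sum_i\alpha_i=1\}$. Assume that a five-linear form satisfies $\abs{\Lambda(F_0,\dots,F_4)}\le KC_\alpha\prod_i\abs{H_i}^{\alpha_i}$ for every $\alpha\in\mathcal O$, whenever $\abs{F_i}\le1_{H_i}$. Then, for every $\alpha\in\mathcal O$ and all simple functions $F_i$,
\begin{equation*}
\abs{\Lambda(F_0,\dots,F_4)}\le KC'_\alpha\prod_i\norm{F_i}_{1/\alpha_i},
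\end{equation*}
where $C'_\alpha$ is independent of $\Lambda$ and $K$.
\end{proposition}

\end{document}
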